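\documentclass[letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Fraisse}{Fra\"{i}ss\'{e}}
\newcommand{\tuple}[1]{\overline{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\zero}{\mathrm{zero}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\pred}{\mathrm{pred}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
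\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{On the Existence of Universal Graphs with Forbidden Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix finitely many finite connected graphs, and consider the countable graphs which contain none of them as a subgraph. Sometimes one of these countable graphs contains all the others. Cherlin, Shelah, and Shi asked whether there is an algorithm that determines when this happens.

We show that there is not. The problem is $\Pi^1_1$-complete, for both weak and strong universality, and even when all but one of the forbidden graphs are fixed. We also reduce the problem for arbitrary finite relational languages to the problem for graphs, answering a question of Cherlin and Shi. Finally, we show that strongly universal graphs, when they exist, can be taken to be hyperarithmetic, and that no single level of the hyperarithmetic hierarchy suffices.
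\end{abstract}

\maketitle

\section*{Overview of results}

Let $\cC$ be a finite set of finite connected graphs. A countable graph with no subgraph in $\cC$ is called universal if it contains a copy of every other such graph (see Definition \ref{def: universal}). The question of which sets $\cC$ admit a universal graph goes back to Rado \cite{Rado}, and has been answered for many families of constraints. Cherlin, Shelah, and Shi \cite{CSS} recast it as a question about existentially closed graphs, and raised the problem of whether it is decidable.

We settle this problem. As in I.~Scott's work on existentially closed groups \cite{Scott}, the ways of completing a finite piece of a structure can be treated as the points of a $\Pi^0_1$-class. Our main result (Theorem \ref{main}) attaches to each $\Pi^0_1$-class a finite set of forbidden subgraphs which admits a universal graph exactly when the class is countable. The construction is first carried out for relational structures, and then moved to graphs by a general transfer theorem (Theorem \ref{transfer}). The same construction shows how much computational power may be needed to build a universal graph (Theorem \ref{degrees}).

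\section*{Introduction}

We begin with the definitions and the history of the problem, and then state our results.

\begin{defn}
\label{def: universal}
A graph is \emph{$\cC$-free} if it has no subgraph, induced or not, isomorphic to a member of $\cC$. A countable $\cC$-free graph $U$ is \emph{weakly universal} if every countable $\cC$-free graph is isomorphic to a subgraph of $U$. It is \emph{strongly universal} if every countable $\cC$-free graph is isomorphic to an induced subgraph of $U$.

The \emph{weak} (respectively \emph{strong}) \emph{universality problem} is the set of all finite sets $\cC$ of finite connected graphs for which there is a weakly (respectively strongly) universal $\cC$-free graph.
\end{defn}

Universal graphs exist when one forbids nothing \cite{Rado}, a complete graph \cite{Henson}, a path \cite{KMP}, or two triangles sharing a vertex \cite{Komjath}. They do not exist when one forbids a single $2$-connected graph that is not complete \cite{FK}. Complete answers are known for finite sets of cycles \cite{CShi-cycles} and for a single tree \cite{CS-tree}, and there is substantial progress on an arbitrary single constraint \cite{CS-block}. The general theory rests on the following theorem.

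\begin{theorem}[\cite{CSS}]
\label{CSS theorem}
Let $\cC$ be a finite set of finite connected graphs, and let $T^*_{\cC}$ be the theory of the existentially closed $\cC$-free graphs.
\begin{enumerate}
\item There is a strongly universal $\cC$-free graph iff $T^*_{\cC}$ has countably many complete types over the empty set.
\item $T^*_{\cC}$ is $\aleph_0$-categorical iff, in its models, the algebraic closure of every finite set is finite.
\end{enumerate}
\end{theorem}

Neither criterion provides an algorithm. The following question is raised in \cite{CSS} and \cite{CShi}, frames the work in \cite{CS-tree} and \cite{CS-block}, and is one of the two subjects of Cherlin's survey \cite{Cherlin}.

\begin{quest}
\label{the question}
Is the weak or the strong universality problem decidable?
\end{quest}

If one forbids \emph{induced} subgraphs instead, then tiling problems can be encoded and the answer is no (see \cite{Cherlin}). That method does not apply here. A $\cC$-free graph remains $\cC$-free when edges are deleted, so the constraints must tolerate every damaged copy of a computation, and a universal graph must contain all of those as well. To our knowledge, Question \ref{the question} has remained open even for arbitrary finite relational languages. Cherlin and Shi \cite{CShi} reduced that more general problem to the problem for graphs with two vertex colours, and asked whether the colours can be removed.

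Our use of $\Pi^0_1$-classes is suggested by work in group theory. Scott \cite{Scott} views the finitely generated groups that solve a finite system of equations and inequations as a $\Pi^0_1$-class, and assembles members of such classes into existentially closed groups by a \Fraisse\ construction. For lower bounds, Scott recovers an encoded computation by searching through an existentially closed group for solutions of finite systems. Our argument has analogues of both steps, but we start from the $\Pi^0_1$-class and design the constraints around it. The class describes the ways in which a counter machine can continue from one configuration. If it is countable, then a \Fraisse\ construction gives a universal structure. Conversely, each member of the class can be recovered from a single point of a universal structure by a search.

Below, $(P_n)_{n<\omega}$ is a standard listing of the $\Pi^0_1$-classes in $2^{\omega}$. Our first theorem answers Question \ref{the question}.

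\begin{restatable*}{theorem}{MainOne}
\label{main}
There are a finite set $\cC_*$ of finite connected graphs and a computable sequence $(F_n)_{n<\omega}$ of finite connected graphs such that, writing $\cC_n=\cC_*\cup\{F_n\}$, the following are equivalent:
\begin{enumerate}
\item There is a strongly universal $\cC_n$-free graph.
\item There is a weakly universal $\cC_n$-free graph.
\item $P_n$ is countable.
\end{enumerate}
The weak and strong universality problems are both $\Pi^1_1$-complete, and in particular undecidable.
\end{restatable*}

The step from relational structures to graphs is general. Together with Corollary \ref{reduction of problems}, it answers the question of Cherlin and Shi.

\begin{restatable*}{theorem}{MainTwo}
\label{transfer}
From a finite relational language $L$ and a finite set $\cD$ of finite connected $L$-structures, one can compute a finite set $\cC$ of finite connected graphs such that the following are equivalent:
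\begin{enumerate}
\item There is a strongly universal $\cC$-free graph.
\item There is a weakly universal $\cC$-free graph.
\item There is a weakly universal $\cD$-free $L$-structure.
\end{enumerate}
\end{restatable*}

Scott shows that the least degree of an existentially closed group is $0'$. Our last theorem answers the corresponding question for universal graphs.

\begin{restatable*}{theorem}{MainThree}
\label{degrees}
If a finite set of finite connected graphs admits a strongly universal graph, then it admits a hyperarithmetic one. For every computable ordinal $\alpha$, there is an $n$ such that a strongly universal $\cC_n$-free graph exists, but every weakly universal $\cC_n$-free graph computes $0^{(\alpha)}$.
\end{restatable*}

Section 1 collects background. Section 2 proves the upper bounds by examining the types of existentially closed structures. Section 3 constructs a counter machine, and Section 4 turns it into a set of forbidden relational structures. Section 5 proves the transfer theorem, and does not depend on Sections 2--4. Section 6 puts the pieces together and records what remains open.

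\section{Background}

Our references for model theory and for hyperarithmetic theory are \cite{Hodges} and \cite{Sacks}. We use the following conventions.
\begin{itemize}
\item Graphs are undirected and have no loops or multiple edges.
\item ``Countable'' includes finite. Structures may be empty, but connected structures are nonempty. Relation symbols have positive arity.
\item A countable structure \emph{computes} a set $X$ if the atomic diagram of each of its copies with domain contained in $\omega$ computes $X$.
\item Hardness and completeness refer to many-one reducibility.
\end{itemize}

\subsection{Forbidden substructures}

\begin{defn}
Let $L$ be a finite relational language and let $A$, $B$ be $L$-structures.
\begin{itemize}
\item A \emph{fact} of $A$ is a true statement $R(\tuple{a})$, where $R\in L$ and $\tuple{a}$ is a tuple from $A$.
\item $A$ is \emph{connected} if it is connected as a graph in which two elements are adjacent when they occur in a common fact.
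\item A \emph{weak embedding} $A\to B$ is an injective map sending facts to facts.
\item $B$ is \emph{$\cD$-free} if no member of $\cD$ weakly embeds in $B$.
\end{itemize}
Weakly and strongly universal $\cD$-free structures are defined as in Definition \ref{def: universal}, using weak embeddings and embeddings respectively.
\end{defn}

We will use \Fraisse's Theorem in the following form (see \cite[Section 7.1]{Hodges}).

\begin{theorem}
\label{fraisse}
Let $\cK$ be a nonempty class of structures in a countable language, axiomatised by universal sentences. Suppose that the finitely generated members of $\cK$ have the joint embedding and amalgamation properties, and fall into countably many isomorphism types. Then some countable member of $\cK$ embeds every countable member of $\cK$.
\end{theorem}

\subsection{Countable $\Pi^0_1$-classes}

A \emph{$\Pi^0_1$-class} is the set of infinite paths through a computable subtree of $2^{<\omega}$. Fix a uniformly computable sequence of trees $(T_n)_{n<\omega}$, with sets of paths $P_n$, such that from any $\Pi^0_1$ definition of a subset of $2^\omega$ one can compute an $n$ for which that subset is $P_n$.

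The next theorem is the effective perfect set theorem, combined with $\Sigma^1_1$-boundedness (see \cite[Chapter III]{Sacks}).

\begin{theorem}
\label{perfect set}
For a $\Sigma^1_1$ set $Z\subseteq 2^{\omega}$, the following are equivalent:
\begin{enumerate}
\item $Z$ is countable.
\item Every member of $Z$ is hyperarithmetic.
\item For some computable ordinal $\alpha$, every member of $Z$ is computable in $0^{(\alpha)}$.
\end{enumerate}
\end{theorem}

Being hyperarithmetic is a $\Pi^1_1$ property, so (2) shows that countability of $Z$ is a $\Pi^1_1$ property of an index for $Z$. The matching lower bounds are also classical, and we recall their proofs.

\begin{lemma}
\label{hard classes}
The set $\{n : P_n \text{ is countable}\}$ is $\Pi^1_1$-hard. For every computable ordinal $\alpha$, some countable $P_n$ has a member that computes $0^{(\alpha)}$.
\end{lemma}

\begin{proof}
Let $S\subseteq\omega^{<\omega}$ be a computable tree. Parse each $X\in 2^{\omega}$ as $0^{k_0}1b_0\,0^{k_1}1b_1\cdots$, where the $b_i$ are bits. The parsing can stop only if $X$ is eventually zero. Consider the $\Pi^0_1$-class of those $X$ for which every sequence $(k_0,\ldots,k_l)$ that is produced lies in $S$. If $S$ has no infinite path, then every member of this class is eventually zero. If $S$ has an infinite path, then the class is uncountable, as the $b_i$ are arbitrary. Since well-foundedness of computable trees is $\Pi^1_1$-complete, the first claim follows.

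For the second, $0^{(\alpha)}$ is a $\Pi^0_2$ singleton \cite[Chapter II]{Sacks}. Adjoining least witnesses to its definition gives a computable tree $S\subseteq\omega^{<\omega}$ with exactly one infinite path, and this path computes $0^{(\alpha)}$. Now use the same construction without the bits $b_i$.
\end{proof}

\subsection{Counter machines}

We need to allow counters to hold an infinite value.

\begin{defn}
A \emph{counter machine} with counters $1,\ldots,d$ consists of a finite set of \emph{states} and a finite set of \emph{instructions} $(q,o,q')$, where $q,q'$ are states and $o$ is one of $\inc_i$, $\dec_i$, $\zero_i$ for some counter $i$.
\begin{itemize}
\item A \emph{configuration} consists of a state and a value in $\omega\cup\{\infty\}$ for each counter. It is \emph{finite} if no value is $\infty$.
\item The instruction $(q,o,q')$ \emph{applies} to a configuration with state $q$, except that $\dec_i$ requires counter $i$ to be nonzero and $\zero_i$ requires it to be zero. It changes the state to $q'$. It adds $1$ to counter $i$ if $o=\inc_i$, and subtracts $1$ if $o=\dec_i$, where $\infty\pm1=\infty$.
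\item A \emph{run} is a finite or infinite sequence of instructions which can be applied in turn, starting from some configuration. It \emph{avoids} a finite sequence $w$ if $w$ does not occur in it as a consecutive block.
\item A state is \emph{deterministic} if at most one instruction applies to each configuration with that state.
\end{itemize}
\end{defn}

Every computable function is computed, on finite configurations, by a counter machine all of whose states are deterministic. The machine can be taken to preserve its inputs and to return its scratch counters to zero \cite{Minsky}. We use such machines freely as subroutines.

\section{Building universal structures from existentially closed ones}

In this section, we prove the upper bounds in Theorems \ref{main} and \ref{degrees}. Fix a finite set $\cC$ of finite connected graphs, or of finite connected $L$-structures. ``Structure'' will mean a $\cC$-free graph or a $\cC$-free $L$-structure accordingly. These form a class axiomatised by universal sentences.

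\subsection{Counting types}

A set of existential formulas is \emph{consistent} if it is realised in some structure. A \emph{$k$-type} is a maximal consistent set of existential formulas in $x_1,\ldots,x_k$. A structure $M$ is \emph{existentially closed} if every existential formula with parameters in $M$ that holds in an extension of $M$ holds in $M$. Every countable structure extends to a countable existentially closed one.

If $M$ is existentially closed, then the existential formulas true of a tuple $\tuple{a}$ form a type. Indeed, if $\varphi$ is consistent with them, then by compactness $\varphi(\tuple{a})$ holds in an extension of $M$, and hence in $M$. Every type arises in this way, so the restriction $p|l$ of a $k$-type $p$ to the first $l$ variables is an $l$-type.

The equivalence below is a version of Theorem \ref{CSS theorem}(1). We include a proof because we need to keep track of its complexity.

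\begin{prop}
\label{types}
There is a strongly universal structure iff there are countably many types. In that case, there is a hyperarithmetic strongly universal structure. The existence of a strongly universal structure is a $\Pi^1_1$ property of $\cC$.
\end{prop}

\begin{proof}
Every type is realised in a countable structure, and hence in any strongly universal one. By maximality, a tuple realises at most one type. This gives one direction.

For the other, suppose there are countably many types. Take a constant $c_p$ for each $k$-type $p$ with $k\geq1$, and put $\tuple{c}_p=(c_{p|1},\ldots,c_{p|k})$. Let $\Sigma$ be the theory consisting of the axioms for structures and all the sets $p(\tuple{c}_p)$.

We claim that $\Sigma$ is consistent. Start with the disjoint union of all finite structures. It is $\cC$-free because the members of $\cC$ are connected, and it satisfies every consistent existential sentence. Given a finite set of types that is closed under restriction, we interpret its constants in order of increasing $k$. When we reach a $k$-type $p$, the sentence $\exists x_k\,\varphi(c_{p|1},\ldots,c_{p|k-1},x_k)$ already holds for every finite conjunction $\varphi$ of members of $p$. So $c_p$ can be interpreted in an elementary extension. The claim follows by compactness.

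Any countable model of $\Sigma$ is strongly universal. To see this, enumerate a countable existentially closed structure as $m_1,m_2,\ldots$, and let $p_k$ be the type of $(m_1,\ldots,m_k)$. Then $m_k\mapsto c_{p_k}$ is an embedding.

We turn to complexity. A consistent existential formula is realised in a structure with no more elements than the formula has variables, so consistency of a single formula is decidable. A set of formulas is a type iff its finite subsets are consistent and every formula outside it is inconsistent with one of them. So the set of types is arithmetical, uniformly in $\cC$, and its countability is $\Pi^1_1$ by Theorem \ref{perfect set}. If it is countable, then all types are computable in a single $0^{(\alpha)}$. Hence they can be listed arithmetically in $0^{(\alpha)}$, and $\Sigma$ is hyperarithmetic. The Henkin construction gives a model of $\Sigma$ that is arithmetical in $\Sigma$.
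\end{proof}

\section{One machine for all $\Pi^0_1$-classes}

We now construct a single counter machine whose runs describe all the classes $P_n$. Forbidden substructures cannot force a computation to start correctly, so we must control the runs from every configuration, including those with infinite values. A similar issue arises when counter machines are embedded in countable subshifts of finite type, as in \cite{ST}.

\subsection{The machine}

Identify $2^{<\omega}$ with $\omega$ by giving the empty string the code $0$ and, if $\sigma$ has code $k$, giving $\sigma^\frown i$ the code $2k+1+i$.

The machine has three named counters $j$, $c$, $s$, and some scratch counters. We think of $j$ as the index of a tree and $c$ as a string. It has distinct states $q_0,q_1,q_2,q_3$, among others, and the only instructions leaving $q_1$ and $q_2$ are
\[ \mathsf{a}=(q_1,\inc_s,q_2),\qquad \mathsf{b}=(q_2,\dec_s,q_2),\qquad \mathsf{z}=(q_2,\zero_s,q_3). \]
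When the machine reaches $q_1$ with $s=n$, it executes the \emph{signal} $w_n=\mathsf{a}\,\mathsf{b}^{n+1}\mathsf{z}$.

Starting at $q_0$, the machine performs a \emph{round} made up of four phases.
\begin{enumerate}
\item Empty $s$ and the scratch counters. Then move the contents of each of $j$ and $c$ to a scratch counter and back, one unit at a time.
\item For each $i\leq c$ with $i\neq j$, set $s$ to $i$, go to $q_1$, and resume from $q_3$.
\item Determine whether $c\in T_j$, and halt if it is not.
\item Choose a bit $i$, replace $c$ by $2c+1+i$, and return to $q_0$.
\end{enumerate}
The phases use disjoint sets of states, and control passes between them only in this cyclic order. The choice is made at the first state of phase 4, which has two outgoing instructions and is entered only from phase 3. All other states are deterministic.

Let $\kappa_n$ be the configuration with state $q_0$ in which $j=n$ and all other counters are zero.

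\subsection{Its runs}

\begin{lemma}
\label{runs}
Let $n<\omega$.
\begin{enumerate}
\item Every infinite run from $\kappa_n$ avoids $w_n$, and reading off the chosen bits is a bijection from these runs onto $P_n$.
\item If $P_n$ is countable, then only countably many runs avoid $w_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider a finite configuration with state $q_0$, in which $c$ codes $\sigma$. Every round finishes or halts after finitely many steps, leaving $j$ unchanged. So an infinite run has infinitely many rounds, and the infinite runs correspond bijectively to the members of $P_j$ that extend $\sigma$. Since $c$ increases from round to round, such a run executes the signal $w_i$ exactly for those $i\neq j$. This proves (1). It also shows that, if $P_n$ is countable, only countably many infinite runs from this configuration avoid $w_n$.

Next consider a configuration with state $q_0$ in which some counter is infinite. The machine never leaves phase 1, so there is only one infinite run.

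Finally, consider an arbitrary configuration. A run from it that never visits $q_0$ makes at most one choice, so there are at most two such infinite runs. Every other infinite run is a finite run followed by an infinite run from a configuration with state $q_0$. There are countably many configurations and countably many finite runs, so (2) follows.
\end{proof}

\section{Universal structures from $\Pi^0_1$-classes}
\label{section: structures}

The goal of this section is the following relational version of our main theorem.

\begin{theorem}
\label{relational}
There are a finite relational language $L$, all of whose symbols have the same arity, a finite set $\cD_*$ of finite connected $L$-structures, and a computable sequence $(D_n)_{n<\omega}$ of finite connected $L$-structures with the following property. Writing $\cD_n=\cD_*\cup\{D_n\}$, there is a weakly universal $\cD_n$-free structure iff $P_n$ is countable.
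\end{theorem}

We first define the forbidden structures, and then prove the two directions in turn.

\subsection{The forbidden structures}

Number the counters of our machine $1,\ldots,d$. The language $L$ has a symbol $R_e$ of arity $2d+2$ for each instruction $e$. If $e=(q,o,q')$, we read the fact
\[ R_e(x,m_1,\ldots,m_d,x',m_1',\ldots,m_d') \]
as making all of the following declarations.
\begin{itemize}
\item $x$ and $x'$ have the sort \emph{node}, and $m_i$ and $m_i'$ have the sort \emph{$i$-numeral}.
\item $x$ has the \emph{label} $(q,\tuple{m})$, and $x'$ has the label $(q',\tuple{m}')$.
\item $x$ \emph{steps by $e$ to} $x'$.
\item If $o=\inc_i$, then $m_i'$ \emph{follows} $m_i$. If $o=\dec_i$, then $m_i$ follows $m_i'$. If $o=\zero_i$, then $m_i$ is \emph{initial}.
\end{itemize}
In particular, the information about counters which justifies a step cannot be deleted without deleting the step.

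\begin{defn}
An $L$-structure is \emph{coherent} if its facts and their declarations satisfy the following.
\begin{enumerate}[label=(S\arabic*)]
\item In each fact as above, $m_i=m_i'$ unless $o$ is $\inc_i$ or $\dec_i$.
\item No element has two different sorts.
\item Each node $x$ has only one label, and there is at most one pair $(e,x')$ such that $x$ steps by $e$ to $x'$.
\item Each numeral follows at most one numeral and is followed by at most one numeral. An initial numeral follows none.
\end{enumerate}
\end{defn}

Any failure of coherence is witnessed by one fact, or by two facts with a common element, and it is preserved by weak embeddings. Let $\cD_*$ contain one copy of each incoherent connected structure with at most two facts. Then $\cD_*$ is finite, and a structure is $\cD_*$-free iff it is coherent.

A nonempty run $\rho$ from a given finite configuration determines a connected coherent structure $A_\rho$. It has a node $x_t$ for each time $t$, an $i$-numeral $(i,v)$ for each value $v$ taken by counter $i$, and one fact recording each step. Let $D_n$ be the structure of the run $w_n$ from the configuration with state $q_1$ in which $s=n$ and all other counters are zero.

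\begin{lemma}
\label{signal}
$D_n$ weakly embeds in a coherent structure $A$ iff $A$ has nodes $x_0,\ldots,x_{n+3}$, each stepping to the next, whose instructions spell $w_n$.
\end{lemma}

\begin{proof}
The forward direction is immediate. Conversely, suppose we are given such nodes. By (S1) and (S3), their labels all have the same $i$-numeral for each $i\neq s$. Their $s$-numerals are
\[ y,\ y_{n+1},\ y_n,\ \ldots,\ y_0,\ y_0, \]
where $y_{n+1}$ follows $y$, each $y_{k+1}$ follows $y_k$, and $y_0$ is initial. By (S4), $y=y_n$. Also $y_0,\ldots,y_{n+1}$ are distinct, since $y_k=y_l$ with $k<l$ would give $y_0=y_{l-k}$, which follows a numeral. The nodes are distinct because their labels are, and elements of different sorts are distinct by (S2). So these elements form a weakly embedded copy of $D_n$.
\end{proof}

\subsection{A universal structure makes $P_n$ countable}

By (S3), each node $u$ of a coherent structure determines a sequence of instructions: start at $u$ and follow the steps for as long as possible. We call this the \emph{itinerary} of $u$.

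\begin{prop}
\label{itineraries}
Let $W$ be a weakly universal $\cD_n$-free structure. Then every infinite run from $\kappa_n$ is the itinerary of a node of $W$. Hence $P_n$ is countable.
\end{prop}

\begin{proof}
Let $\rho$ be such a run. By Lemmas \ref{runs}(1) and \ref{signal}, $A_\rho$ is $\cD_n$-free, so it weakly embeds in $W$. The image of $x_0$ has itinerary $\rho$. As $W$ is countable, there are only countably many such runs, and Lemma \ref{runs}(1) shows that $P_n$ is countable.
\end{proof}

\subsection{A countable $P_n$ gives a universal structure}

To apply \Fraisse's Theorem, we replace the relations by unary functions.

\begin{defn}
An \emph{$n$-algebra} is a set, partitioned into nodes and $i$-numerals for $1\leq i\leq d$, with the following additional structure.
\begin{itemize}
\item Each sort of numerals has an injective map $\suc$ to itself. The map $\pred$ inverts $\suc$ on its image and fixes the remaining numerals.
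\item Each node $x$ has a state and, for each $i$, an $i$-numeral $r_i(x)$.
\item Each node $x$ either is \emph{terminal}, or has an instruction $(q,o,q')$ and a next node $x^+$. In the second case, $x$ has state $q$, $x^+$ has state $q'$, and for each $i$:
\begin{itemize}
\item if $o=\inc_i$, then $r_i(x^+)=\suc(r_i(x))$;
\item if $o=\dec_i$, then $r_i(x)=\suc(r_i(x^+))$;
\item otherwise $r_i(x^+)=r_i(x)$, and if $o=\zero_i$, then this numeral is not in the image of $\suc$.
\end{itemize}
\item For no node $x$ does the sequence of instructions of $x,x^+,x^{++},\ldots$ begin with $w_n$.
\end{itemize}
\end{defn}

We regard $n$-algebras as first-order structures, with unary predicates for sorts, states, and instructions. Each function is the identity wherever it has not been specified. The conditions on numerals say that $\pred(\suc(m))=m$, and that $\pred(m)=m$ whenever $\suc(\pred(m))\neq m$. This last inequation expresses that $m$ is outside the image of $\suc$. So the $n$-algebras are axiomatised by universal sentences \emph{in one variable}.

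Under $\suc$, the numerals split into components, each of which is a copy of $\omega$, a copy of $\mathbb{Z}$, or a finite cycle. Give the numerals in a copy of $\omega$ their usual values, and give all other numerals the value $\infty$. Each node $x$ then determines a configuration, and the instructions of $x,x^+,\ldots$ form a run from that configuration which avoids $w_n$.

\begin{lemma}
\label{universal algebra}
If $P_n$ is countable, then some countable $n$-algebra embeds every countable $n$-algebra.
\end{lemma}

\begin{proof}
We check the hypotheses of Theorem \ref{fraisse}. All symbols are unary and all axioms have one variable. Hence, if two $n$-algebras intersect in a common subalgebra, possibly empty, then their union is an $n$-algebra. This gives joint embedding and amalgamation.

It remains to count the finitely generated $n$-algebras. The numerals $r_i(x)$ and $r_i(x^+)$ lie in the same component, so a finitely generated algebra has finitely many components of numerals. There are countably many possibilities for this part of the algebra. Now add the generating nodes one at a time. To add a node $x$ along with $x^+,x^{++},\ldots$, it is enough to specify:
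\begin{itemize}
\item the state and the numerals of $x$;
\item the run of $x$, which then determines the states and numerals of $x^+,x^{++},\ldots$;
\item whether this sequence of nodes ever reaches a node that has already been listed, possibly earlier in the same sequence, and if so, the first time that it does and the node that it reaches.
\end{itemize}
There are countably many possibilities for each item, using Lemma \ref{runs}(2) for the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relational}]
One direction is Proposition \ref{itineraries}. For the other, associate to each $n$-algebra $B$ the $L$-structure $B^L$ with the same domain, whose facts are
\[ R_e(x,r_1(x),\ldots,r_d(x),x^+,r_1(x^+),\ldots,r_d(x^+)) \]
for each non-terminal node $x$, where $e$ is the instruction of $x$. This structure is coherent, and it is $D_n$-free by Lemma \ref{signal}. An embedding of $n$-algebras is a weak embedding of the associated $L$-structures.

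By Lemma \ref{universal algebra}, it suffices to show that each countable $\cD_n$-free structure $A$ weakly embeds in $B^L$ for some countable $n$-algebra $B$. Treat the elements of $A$ which occur in no fact as $1$-numerals. Put $\suc(m)=m'$ whenever $m'$ follows $m$. After each numeral that is followed by nothing, append a new copy of $\omega$ of the same sort. By (S4), $\suc$ is well defined and injective, and no initial numeral is in its image. By (S3), we can read off the state and numerals of each node from its label, and its instruction and next node from its step. Nodes that do not step are terminal. By (S1), (S2), and Lemma \ref{signal}, the result is an $n$-algebra $B$. Every fact of $A$ is a fact of $B^L$, as required.
\end{proof}

\section{From structures to graphs}
\label{section: graphs}

In this section, we prove the transfer theorem.

\MainTwo

Each element of a structure will be represented by a rigid graph made of triangles, and each fact by a vertex lying in no triangle. The main issue is that the class will also contain graphs that represent nothing, and these may be attached to the meaningful part. To control them, we bound the size of connected unions of triangles, much as triangles are confined in the bowtie-free graphs of \cite{Komjath} and \cite{CSS}. We also allow each remaining vertex only boundedly many neighbours in the meaningful part.

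\begin{notation}
Throughout the section, $L$ and $\cD$ are arbitrary. We may assume that $L$ is nonempty, since adding an unconstrained unary symbol does not affect (3). Let $r$ be the largest arity in $L$.
\end{notation}

\subsection{The forbidden graphs}

Let $\Pi$ be the set of pairs $(R,i)$, where $R\in L$ and $i$ is an argument place of $R$. Take the tree consisting of three paths of lengths $1$, $2$, and $2|\Pi|+1$ with a common endpoint. Let $Q$ be obtained from it by adding a vertex adjacent to all the others, and let $N$ be the number of vertices of $Q$. Then $Q$ is connected, has no nontrivial automorphism, and has every edge in a triangle. Choose $|\Pi|$ pairwise non-adjacent vertices of $Q$, index them by $\Pi$, and call them \emph{ports}.

\begin{defn}
The \emph{clusters} of a graph $G$ are the vertex sets of the connected components that remain after deleting all edges that lie in no triangle. Consider the following conditions on $G$.
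\begin{enumerate}[label=(G\arabic*)]
\item Every cluster has at most $N$ vertices.
\item Every subgraph isomorphic to $Q$ is induced.
\end{enumerate}
Under these conditions, each copy of $Q$ occupies a whole cluster and has a unique isomorphism with $Q$. We call these copies \emph{cells}; their ports are well defined. A vertex is \emph{loose} if it lies in no cell.

Let $\Str(G)$ be the $L$-structure whose elements are the cells, in which $R(c_1,\ldots,c_k)$ holds iff some loose vertex is adjacent to port $(R,i)$ of $c_i$ for every $i\leq k$. Such a vertex is a \emph{witness} for the fact.

We say $G$ is \emph{$\cD$-good} if it satisfies (G1), (G2), and the following.
\begin{enumerate}[label=(G\arabic*),start=3]
\item No edge joins two distinct cells.
\item Each loose vertex has at most $r$ neighbours that lie in cells.
\item $\Str(G)$ is $\cD$-free.
\end{enumerate}
\end{defn}

\begin{lemma}
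\label{subgraphs}
For each $k\leq5$, the conjunction of \textup{(G1)--(G$k$)} passes to subgraphs. If $G$ satisfies \textup{(G1)--(G3)} and $H$ is a subgraph of $G$, then $\Str(H)$ weakly embeds in $\Str(G)$.
\end{lemma}

\begin{proof}
Clusters of $H$ are contained in clusters of $G$, and copies of $Q$ in $H$ are copies of $Q$ in $G$. This deals with $k\leq 3$, and shows that every cell of $H$ is a cell of $G$ with the same ports.

Suppose that $v$ is loose in $H$ and has a neighbour in a cell $c$ of $H$. Then $v\notin c$, so $v$ is loose in $G$ by (G3). It follows that (G4) passes to $H$, and that every witness in $H$ is a witness in $G$. So the inclusion of cells is a weak embedding, and (G5) passes to $H$ as well.
\end{proof}

\begin{lemma}
\label{finite basis}
One can compute a finite set $\cC$ of finite connected graphs such that a graph is $\cC$-free iff it is $\cD$-good.
\end{lemma}

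\begin{proof}
Suppose $G$ is not $\cD$-good, and consider the first condition that fails. In each case, $G$ has a connected subgraph of bounded size which fails the same condition.
\begin{itemize}
\item For (G1), take a tree with $N$ edges, each lying in a triangle, together with one triangle on each edge.
\item For (G2), take a copy of $Q$ with an extra edge.
\item For (G3), take two cells and an edge between them.
\item For (G4), take a loose vertex, $r+1$ of its edges into cells, and those cells.
\item For (G5), take the cells in a weakly embedded copy of some $D\in\cD$, and one witness for each fact of $D$ with its edges to the relevant ports. This is connected because $D$ is.
\end{itemize}
We can compute a bound $b$ on the number of vertices of these subgraphs. Let $\cC$ contain one copy of each connected graph with at most $b$ vertices that is not $\cD$-good. We have shown that $\cC$-free graphs are $\cD$-good, and the converse is Lemma \ref{subgraphs}.
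\end{proof}

\begin{defn}
For an $L$-structure $A$, let $\Gamma(A)$ be the following graph. It has disjoint copies $Q_a$ of $Q$ for $a\in A$. For each fact $R(a_1,\ldots,a_k)$, it has one further vertex, whose neighbours are port $(R,i)$ of $Q_{a_i}$ for $i\leq k$.
\end{defn}

Since ports are pairwise non-adjacent, the further vertices lie in no triangle. So $\Gamma(A)$ satisfies (G1)--(G4), its cells are the $Q_a$, and $\Str(\Gamma(A))\cong A$.

\begin{prop}
\label{graph to structure}
If $U$ is a weakly universal $\cD$-good graph, then $\Str(U)$ is a weakly universal $\cD$-free structure.
\end{prop}

\begin{proof}
$\Str(U)$ is countable and $\cD$-free. If $A$ is countable and $\cD$-free, then $\Gamma(A)$ is $\cD$-good, so it is isomorphic to a subgraph of $U$. By Lemma \ref{subgraphs}, $A$ weakly embeds in $\Str(U)$.
\end{proof}

\subsection{Building a strongly universal graph}

Now suppose that $W$ is a weakly universal $\cD$-free structure. Let $K$ be the disjoint union of copies $Q_w$ of $Q$, for $w\in W$. These will be the cells of our universal graph. We first describe how a loose vertex may be attached to them.

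\begin{defn}
A set of vertices of $K$ is \emph{admissible} if:
\begin{itemize}
\item it has at most $r$ elements, no two of them adjacent; and
\item for every $R\in L$, of arity $k$ say, and all $w_1,\ldots,w_k\in W$, if it contains port $(R,i)$ of $Q_{w_i}$ for every $i\leq k$, then $R(w_1,\ldots,w_k)$ holds in $W$.
\end{itemize}
Let $\cJ$ be the class of countable graphs which satisfy (G1), contain no copy of $Q$, and have each vertex \emph{tagged} with an admissible set so that adjacent vertices have disjoint tags. Embeddings between members of $\cJ$ are required to be induced and to preserve tags.
\end{defn}

\begin{lemma}
\label{loose part}
Some $J\in\cJ$ embeds every member of $\cJ$.
\end{lemma}

\begin{proof}
Write $X\leq Y$ if $X$ is an induced subgraph of $Y$, with the same tags, which contains every triangle of $Y$ that it meets. This relation is transitive. If $X\leq Y$, then the clusters of $X$ are clusters of $Y$.

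Suppose $X\leq Y$ and $X\leq Z$ in $\cJ$. Let $V$ be the union of $Y$ and $Z$, made disjoint outside $X$, with no additional edges. Every triangle of $V$ lies in $Y$ or in $Z$. A triangle of $Z$ that meets $Y$ meets $X$, and so lies in $X$. Hence $Y\leq V$, and likewise $Z\leq V$. It follows that each cluster of $V$ is a cluster of $Y$ or of $Z$. A copy of $Q$ would lie within a cluster, so $V\in\cJ$.

There are countably many admissible sets, and hence countably many finite members of $\cJ$ up to isomorphism. By repeated amalgamation, we can therefore build a chain $\emptyset=J_0\leq J_1\leq\cdots$ of finite members of $\cJ$ with the following property: whenever $X\leq J_k$ and $X\leq Y$ with $Y\in\cJ$ finite, there is an embedding $f$ of $Y$ into some $J_l$ which fixes $X$ and has $f(Y)\leq J_l$. Let $J$ be the union of the chain. Each $J_k\leq J$, so $J\in\cJ$.

Every member of $\cJ$ is the union of a chain $\emptyset=Y_0\leq Y_1\leq\cdots$ of finite unions of its clusters. The property above allows us to embed the $Y_k$ in $J$ successively, each embedding extending the last.
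\end{proof}

\begin{prop}
\label{structure to graph}
Let $U$ be obtained from the disjoint union of $K$ and $J$ by joining each vertex of $J$ to the vertices in its tag. Then $U$ is a strongly universal $\cD$-good graph.
\end{prop}

\begin{proof}
No tag contains two adjacent vertices, and adjacent vertices have disjoint tags. So every triangle of $U$ lies in $K$ or in $J$, and the clusters of $U$ are those of $K$ and of $J$. Since $J$ contains no copy of $Q$, the cells of $U$ are exactly the $Q_w$, and (G1)--(G4) hold. By admissibility, $Q_w\mapsto w$ is a weak embedding of $\Str(U)$ in $W$. This gives (G5).

Let $G$ be a countable $\cD$-good graph, and choose a weak embedding $f\colon\Str(G)\to W$. Map each cell $c$ of $G$ isomorphically onto $Q_{f(c)}$. By (G3), this defines an induced embedding $g$ of the union of the cells into $K$.

Tag each loose vertex of $G$ with the image under $g$ of its set of neighbours in cells. By (G4), each tag has at most $r$ elements. Since cells are clusters, no triangle contains both a loose vertex and a vertex of a cell. So no tag contains adjacent vertices, and adjacent loose vertices have disjoint tags. If the tag of $v$ contains port $(R,i)$ of $Q_{w_i}$ for every $i$, then $w_i=f(c_i)$ for some cells $c_i$, and $v$ witnesses $R(c_1,\ldots,c_k)$. Hence $R(w_1,\ldots,w_k)$ holds in $W$, and the tag is admissible.

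The subgraph induced on the loose vertices is thus a member of $\cJ$, and so has an embedding $h$ into $J$. Since $h$ preserves tags, $g\cup h$ also preserves adjacency and non-adjacency between loose vertices and cells. It is therefore an induced embedding of $G$ in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Take $\cC$ from Lemma \ref{finite basis}. That (1) implies (2) is immediate, (2) implies (3) by Proposition \ref{graph to structure}, and (3) implies (1) by Proposition \ref{structure to graph}.
\end{proof}

\section{The complexity of universal graphs}

\subsection{The universality problem}

We can now prove our main result.

\MainOne

\begin{proof}
Take $L$, $\cD_*$, and $D_n$ from Section \ref{section: structures}. Let $\cC_*$ be the set given by Lemma \ref{finite basis} for $\cD_*$, and let $F_n=\Gamma(D_n)$. This graph is connected because $D_n$ is.

We claim that a $\cD_*$-good graph $G$ has a subgraph isomorphic to $F_n$ iff $D_n$ weakly embeds in $\Str(G)$. The forward direction follows from Lemma \ref{subgraphs}. For the converse, recall that all symbols of $L$ have arity $r$. By (G4), a witness for a fact has no neighbours in cells besides the $r$ ports belonging to that fact, and these ports determine the fact. So distinct facts have distinct witnesses. The cells of a copy of $D_n$, with one witness for each of its facts, therefore form a copy of $F_n$.

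Thus the $\cC_n$-free graphs are exactly the $\cD_n$-good graphs. The equivalence of (1), (2), and (3) now follows from Theorem \ref{relational} and Propositions \ref{graph to structure} and \ref{structure to graph}. By Lemma \ref{hard classes}, both universality problems are $\Pi^1_1$-hard.

The strong problem is $\Pi^1_1$ by Proposition \ref{types}. To handle the weak problem, we reduce it to the strong one. Given $\cC$, work in the language with one binary relation, and let $\cD$ consist of a loop and all orientations of the members of $\cC$. A structure is $\cD$-free iff it has no loops and its underlying graph is $\cC$-free. The underlying graph of a weakly universal $\cD$-free structure is a weakly universal $\cC$-free graph. Conversely, a weakly universal $\cC$-free graph, viewed as a symmetric relation, is a weakly universal $\cD$-free structure. Applying Theorem \ref{transfer} to $\cD$ completes the reduction.
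\end{proof}

\begin{cor}
\label{reduction of problems}
The weak and strong universality problems for finite sets of finite connected structures, in arbitrary finite relational languages, are each many-one reducible to either universality problem for graphs.
\end{cor}

\begin{proof}
For weak universality, this is Theorem \ref{transfer}. Strong universality for structures is $\Pi^1_1$ by Proposition \ref{types}, so Theorem \ref{main} applies.
\end{proof}

\subsection{Degrees of universal graphs}

The search in Proposition \ref{itineraries} is effective, and this gives our last theorem.

\MainThree

\begin{proof}
The first statement is part of Proposition \ref{types}. For the second, use Lemma \ref{hard classes} to choose $n$ such that $P_n$ is countable and has a member $X$ computing $0^{(\alpha)}$. A strongly universal $\cC_n$-free graph exists by Theorem \ref{main}.

Let $U$ be any weakly universal $\cC_n$-free graph, and let $\rho$ be the run from $\kappa_n$ whose sequence of chosen bits is $X$. By Propositions \ref{graph to structure} and \ref{itineraries}, $\rho$ is the itinerary of a node of $\Str(U)$. This node is a finite set of vertices of $U$, which we fix as a parameter.

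From $U$ we can enumerate the cells, with their ports, by searching for copies of $Q$. We can also enumerate the facts of $\Str(U)$ by searching for witnesses: by (G3), a vertex adjacent to a port of a cell is loose iff it lies outside that cell. Starting from the fixed node, we repeatedly search for a fact by which the current node steps. Each search succeeds, and (S3) guarantees that it finds the next instruction of $\rho$ and the next node. So $U$ computes $\rho$, and hence $X$ and $0^{(\alpha)}$.
\end{proof}

\begin{rem}
Unlike the situation for groups in \cite{Scott}, none of this complexity is forced by existential closure. It is decidable whether an existential formula over a finite $\cC$-free graph can be realised in a $\cC$-free extension. So the usual step-by-step construction always gives a computable existentially closed $\cC$-free graph. The complexity in Theorem \ref{degrees} comes from having to realise every type.
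\end{rem}

\subsection{Remaining questions}

Theorem \ref{main} shows that the universality problem is undecidable for some fixed number of constraints, but the number we obtain is very large. It does not address a single constraint, the case studied in \cite{CS-tree} and \cite{CS-block}. Our examples also rely on infinite algebraic closure, which is already present in the chains of numerals. So they leave open the decision problem for the stronger property in Theorem \ref{CSS theorem}(2).

\begin{quest}[see \cite{Cherlin}]
Given a finite set $\cC$ of finite connected graphs, can one decide whether $T^*_{\cC}$ is $\aleph_0$-categorical?
\end{quest}

\begin{thebibliography}{CShi01}

\bibitem[Che11]{Cherlin}
G.~Cherlin, Forbidden substructures and combinatorial dichotomies: WQO and universality, \emph{Discrete Math.} 311 (2011), 1543--1584.

\bibitem[CS07]{CS-tree}
G.~Cherlin and S.~Shelah, Universal graphs with a forbidden subtree, \emph{J. Combin. Theory Ser. B} 97 (2007), 293--333.

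\bibitem[CS16]{CS-block}
G.~Cherlin and S.~Shelah, Universal graphs with a forbidden subgraph: block path solidity, \emph{Combinatorica} 36 (2016), 249--264.

\bibitem[CSS99]{CSS}
G.~Cherlin, S.~Shelah, and N.~Shi, Universal graphs with forbidden subgraphs and algebraic closure, \emph{Adv. in Appl. Math.} 22 (1999), 454--491.

\bibitem[CShi96]{CShi-cycles}
G.~Cherlin and N.~Shi, Graphs omitting a finite set of cycles, \emph{J. Graph Theory} 21 (1996), 351--355.

\bibitem[CShi01]{CShi}
G.~Cherlin and N.~Shi, Forbidden subgraphs and forbidden substructures, \emph{J. Symbolic Logic} 66 (2001), 1342--1352.

\bibitem[FK97]{FK}
Z.~F\"uredi and P.~Komj\'ath, On the existence of countable universal graphs, \emph{J. Graph Theory} 25 (1997), 53--58.

\bibitem[Hen71]{Henson}
C.~W. Henson, A family of countable homogeneous graphs, \emph{Pacific J. Math.} 38 (1971), 69--83.

\bibitem[Hod93]{Hodges}
W.~Hodges, \emph{Model Theory}, Cambridge University Press, 1993.

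\bibitem[Kom99]{Komjath}
P.~Komj\'ath, Some remarks on universal graphs, \emph{Discrete Math.} 199 (1999), 259--265.

\bibitem[KMP88]{KMP}
P.~Komj\'ath, A.~H. Mekler, and J.~Pach, Some universal graphs, \emph{Israel J. Math.} 64 (1988), 158--168.

\bibitem[Min67]{Minsky}
M.~L. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem[Rad64]{Rado}
R.~Rado, Universal graphs and universal functions, \emph{Acta Arith.} 9 (1964), 331--340.

\bibitem[Sac90]{Sacks}
G.~E. Sacks, \emph{Higher Recursion Theory}, Springer, 1990.

\bibitem[ST13]{ST}
V.~Salo and I.~T\"orm\"a, Constructions with countable subshifts of finite type, \emph{Fund. Inform.} 126 (2013), 263--300.

\bibitem[Sco24]{Scott}
I.~Scott, On effective constructions of existentially closed groups, arXiv preprint, April 2024.

\end{thebibliography}

\end{document}
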